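\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\APX}{\mathsf{APX}_1}
\newcommand{\APC}{\mathsf{APC}_1}
\newcommand{\PV}{\mathsf{PV}_1}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\prMA}{\mathsf{prMA}}
\newcommand{\Avoid}{\mathsf{Avoid}}
\newcommand{\Log}{\mathsf{Log}}
\newcommand{\dwPHP}{\mathsf{dwPHP}}
\newcommand{\Ax}{\mathsf{Ax}}
\newcommand{\IND}{\text{-}\mathrm{IND}}
\newcommand{\LIND}{\text{-}\mathrm{LIND}}
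\newcommand{\cL}{\mathcal{L}}
\newcommand{\hL}{\widehat{\mathcal{L}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fail}{Fail}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cl}{cl}

\title{Approximate Counting, Induction, and the Threshold for Riis' Dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Korten, Li, Oliveira, and Ren recently showed that the relativized approximate counting theory $\APX$ proves no finite combinatorial principle that fails in an infinite structure. Riis had shown the same for $\sS^2_2$. We prove this dichotomy for a single theory that contains both, and we determine how much induction on the counting oracle $\P$ it tolerates.

The dichotomy holds for $\APX+\sS^2_2+\sS^1_2(\P)$, even with $\Sigma^b_2(\P)$-induction of length $n^{o(1)}$, where $n$ is the input length. It fails for induction of length $n^{\varepsilon}$, for every $\varepsilon>0$. In fact, $\APX+\sT^1_2(\P)$ already proves the dual weak pigeonhole principle. The same idea solves Range Avoidance in $\mathsf{FP}^{\prMA}$ on all inputs. We also show that the dichotomy does not extend to full conservativity: relativized $\APX$ proves a $\forall\Sigma^b_1$ sentence that $\sS^2_2$ does not.
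\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context and Motivation}

The weak pigeonhole principle holds for finite sets and fails for infinite ones. Any proof of it must therefore use an axiom that is sensitive to finiteness. Riis \cite{Rii94} showed that a fair amount of induction is not: if a first-order sentence has an infinite model, then relativized $\sS^2_2$ cannot prove that it has no finite models (see \cite{Mul21} for an extension). This is optimal in Buss' hierarchy, since $\sT^2_2$ proves the weak pigeonhole principle \cite{MPW02}.

The same question can be asked about probabilistic reasoning. Je\v{r}\'abek's theory $\APC$ \cite{Jer07} postulates the dual weak pigeonhole principle ($\dwPHP$) outright. Chen, Li, Oliveira, and Williams \cite{CLOW26} proposed a weaker theory $\APX$, which adds to $\PV$ a symbol $\P$ for estimating the acceptance probabilities of circuits, together with four local axioms. The main theorem of Korten, Li, Oliveira, and Ren \cite{KLOR26} is that Riis' dichotomy also holds for relativized $\APX$.

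These two theorems concern incomparable theories, and neither says anything about a proof that uses induction and counting together. The natural common generalization would give $\sS^2_2$ full access to $\P$ and its axioms. We show that this statement is false, and we locate the point at which it becomes true.

\subsection{Results}

We use the notation of \cite{KLOR26}. Let $\cL$ be a finite language of function and constant symbols. The oracle language $\hL$ has a symbol $\widehat f(N,\bar x)$ for each $f\in\cL$, so that a value of $N$ selects an $\cL$-structure on $[N]=\{0,\dots,N-1\}$. For an $\cL$-formula $\phi(\bar x)$, put
\[
\Theta_\phi\;=\;\forall N\ge1\;\bigl(\operatorname{Closed}(N)\to\exists\bar x<N\;\phi^{[N]}(\bar x)\bigr).
\]
Here $\operatorname{Closed}(N)$ says that each $\widehat f(N,\cdot)$ maps tuples from $[N]$ into $[N]$. The formula $\phi^{[N]}$ is obtained by replacing each $f$ with $\widehat f(N,\cdot)$ and bounding all quantifiers by $N$.

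\subsubsection{A Dichotomy for Counting and Induction Together}

Write $\|b\|$ for the bit length of $b$. A polynomial-time function $\ell$ is \emph{short} if $\ell(b)\le\|b\|^{o(1)}$. In Section~\ref{sec:theories} we define a theory $\APX^\ell(\hL)$ that contains
\[
\APX(\hL)\;+\;\sS^2_2(\hL)\;+\;\sS^1_2(\hL,\P)\;+\;\Sigma^b_2(\hL,\P)\IND^\ell,
\]
where the last scheme is induction from $0$ to $\ell(b)$.

\begin{theorem}[Dichotomy for counting with induction]\label{thm:main}
Let $\ell$ be short, and let $\phi(\bar x)$ be any $\cL$-formula. If $\forall\bar x\,\neg\phi(\bar x)$ has an infinite model, then $\APX^\ell(\hL)\nvdash\Theta_\phi$.
\end{theorem}

This contains the main theorem of \cite{KLOR26} and Riis' theorem for $\sS^2_2$. If $\exists\bar x\,\phi$ is logically valid, then $\PV(\hL)\vdash\Theta_\phi$ \cite[Section 6.4]{KLOR26}. Hence, for $\exists\bar x\,\phi$ true in all finite structures, $\APX^\ell(\hL)$ proves $\Theta_\phi$ if and only if $\PV(\hL)$ does, if and only if there is no infinite counterexample.

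For example, \cite{KLOR26} express the retraction weak pigeonhole principle by
\[
\phi_{\rm r}(x)\;=\;h(f_0(x))\ne x\;\lor\;h(f_1(x))\neq x\;\lor\;f_0(x)=f_1(x).
\]
Its negation is satisfied on $\mathbb N$ by $f_b(x)=2x+b$ and $h(y)=\lfloor y/2\rfloor$. So this principle remains unprovable in $\APX^\ell(\hL)$.

\subsubsection{The Threshold}

The next theorem shows that slightly more interaction between counting and induction destroys the dichotomy. For a finite, possibly empty set $O$ of oracle symbols, let $\dwPHP(O)$ state that no $O$-oracle circuit maps $\zo^n$ onto $\zo^{n+1}$. Let $\W$ be a function that finds satisfying assignments of $O$-oracle circuits.

\begin{theorem}[Counting and induction prove $\dwPHP$]\label{thm:upper}
Each of the following theories proves $\dwPHP(O)$:
\begin{enumerate}
\item $\APX(O)+\Sigma^b_2(O,\P)\IND^\ell$, where $\ell(b)=\lfloor\|b\|^{1/k}\rfloor$ for any fixed $k\ge1$;
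\item $\APX(O)+\sT^1_2(O,\P)$;
\item $\APX(O\cup\{\W\})+\sS^1_2(O,\P,\W)$ together with the witness axiom for $\W$.
\end{enumerate}
For $O=\hL$, each of them proves $\Theta_{\phi_{\rm r}}$.
\end{theorem}

Thus the dichotomy holds for induction of length $\|b\|^{o(1)}$ and fails for length $\|b\|^{\varepsilon}$. Items 2 and 3 give a second description of the boundary. Theorem~\ref{thm:main} allows $\NP$ queries and counting queries to be interleaved freely, but allowing either kind to be nested freely inside the other yields $\dwPHP$. The only counting theory shown to prove $\dwPHP$ in \cite{KLOR26} has multiplicative-error axioms. By item 2, the additive axioms suffice in the presence of $\NP$ induction.

\paragraph{Complexity-theoretic implication.} In the Range Avoidance problem ($\Avoid$), we are given a circuit $g\colon\zo^n\to\zo^{n+1}$ and must find a string outside its range.

\begin{theorem}\label{thm:avoid}
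$\Avoid\in\mathsf{FP}^{\prMA}$. The algorithm is correct on every input, however the queries outside the promise are answered.
\end{theorem}

The closest earlier result is due to Ren and Williams \cite{RW26}. Their $\mathsf{FP}^{\prMA}$ algorithm uses the PCP theorem and one bit of advice, and it succeeds on infinitely many input lengths. It is also single-valued, which ours is not, so we do not recover their unconditional circuit lower bound. We do obtain the following equivalence. Its forward direction was proved in \cite{AGHK11} from the stronger hypothesis $\mathsf{prAM}\subseteq\P^{\NP}$.

\begin{corollary}\label{cor:derand}
Every problem in $\prMA$ can be solved in $\P^{\NP}$ if and only if some language in $\mathsf{E}^{\NP}$ needs circuits of size $\Omega(2^n/n)$ for all large $n$.
\end{corollary}

\subsubsection{Principles with Built-in Structure}

One might hope that the dichotomy is a special case of a conservation theorem for all $\forall\Sigma^b_1$ sentences. This is not so.

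\begin{theorem}[Non-conservativity]\label{thm:orient}
There is a $\forall\Sigma^b_1(\alpha)$ sentence, not involving $\P$, that is provable in $\APX(\alpha)$ but not in $\sS^2_2(\alpha)$. In particular, it is not provable in $\PV(\alpha)$.
\end{theorem}

Conversely, $\sS^2_2(\alpha)$ proves the totality of black-box local search, which is hard for randomized algorithms \cite{Ald83}. The search problems provably total in $\APX(\alpha)$ have efficient randomized algorithms, since calls to $\P$ can be answered by sampling. So the theory in Theorem~\ref{thm:main} is strictly stronger than both earlier ones, already for $\forall\Sigma^b_1$ sentences.

Our unprovability results are all relativized. Whether unrelativized $\APX$ proves the retraction principle remains open.

\subsection{Techniques}

\paragraph{Unprovability (Theorem~\ref{thm:main}).} From \cite{KLOR26} we take the adversary that lazily builds a random partial matching between $[N]$ and an infinite model. We also take the idea of comparing its answers with probabilities evaluated at the final matching. Their analysis uses the randomness of every extension of the matching. This is lost once $\NP$ queries are allowed, because a positive answer forces a worst-case extension. We show that forced extensions do little harm. Sampling matches every point that a counting query inspects with noticeable probability, so points that are forced later have little influence on that query.

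A few $\NP$ queries about $\P$ itself are then answered by looking ahead in the game. Each one doubles the length of the play, much as in the conservation results of \cite{BKT93}. Herbrand saturation \cite{Avi02} turns the resulting strategy into a model of all the induction schemes at once.

\paragraph{Provability (Theorems~\ref{thm:upper} and~\ref{thm:avoid}).} A surjection $\zo^n\to\zo^{2n}$ lets one encode a huge table by the $n$-bit root of a binary tree \cite{GGM86,PWW88,Jer04,Kor21}. Checking that a root encodes a table exactly takes a universal quantifier. Checking that it does so on most entries takes one call to $\P$. This saves a quantifier and gives an approximate choice principle with $n$-bit choice functions. We then derive a contradiction by a halving argument in the spirit of \cite{MPW02}, restoring density with shifts as in \cite{Lau83}. Approximate choice keeps the circuits from growing along the way.

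\section{Preliminaries}

\subsection{Bounded Arithmetic}

We write $n\in\Log$ if $n=\|u\|$ for some $u$. Let $K$ be a finite set of oracle symbols with polynomial bounds on their output lengths. The universal theory $\PV(K)$ has function symbols for the polynomial-time algorithms with oracles $K$, and it proves quantifier-free induction. A \emph{standard structure} interprets $K$ by arbitrary functions that obey the length bounds, and interprets the other symbols by their algorithms.

A $K$-circuit is a Boolean circuit with oracle gates for $K$. The length $\|C\|$ of its description bounds its number of inputs, its number of gates, and the lengths of its oracle calls.

The classes $\Sigma^b_1(K)$ and $\Sigma^b_2(K)$ consist of the formulas $\exists y\le t\;\theta$ and $\exists y\le t\,\forall z\le t'\;\theta$, where $\theta$ is quantifier-free in the language of $\PV(K)$. For a class $\Psi$, the scheme $\Psi\IND^\ell$ is
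\[
\psi(0)\land\forall i<\ell(b)\,\bigl(\psi(i)\to\psi(i+1)\bigr)\to\psi(\ell(b))\qquad(\psi\in\Psi,\text{ with parameters}).
\]
For $\ell(b)=\|b\|$ it is called $\Psi\LIND$. Over $\PV(K)$, the scheme $\Sigma^b_i(K)\LIND$ axiomatizes $\sS^i_2(K)$, and the scheme with $\ell(b)=b$ axiomatizes $\sT^i_2(K)$.

\subsection{Conservation and Witnessing Theorems}

\begin{theorem}[Buss \cite{Bus90}]\label{thm:buss}
For any set $\Ax$ of universal sentences, $\sS^2_2(K)+\Ax$ is $\forall\Sigma^b_2(K)$-conservative over $\sT^1_2(K)+\Ax$.
\end{theorem}

The theorem is usually stated with $\Ax$ empty. For the general case, move the finitely many axioms used in a proof into the conclusion, and bound their quantifiers by Parikh's theorem.

\begin{theorem}[Avigad {\cite[Section 3]{Avi02}}]\label{thm:avigad}
Every consistent universal theory has a model $\cH$ with the following property. If $\theta$ is quantifier-free with parameters from $\cH$ and $\cH\models\forall\bar x\,\exists y\;\theta(\bar x,y)$, then there are finitely many terms $t_j$, with parameters from $\cH$, such that $\cH\models\forall\bar x\;\bigvee_j\theta(\bar x,t_j(\bar x))$.
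\end{theorem}

We also use Herbrand's theorem: if a universal theory is inconsistent, then so is a finite set of closed instances of its axioms.

\section{\texorpdfstring{$\APX$}{APX1} and Its Extensions by Induction}\label{sec:theories}

The symbol $\P$ satisfies $\|\P(C,\Delta)\|\le\|C\|+2\|\Delta\|$, and $\P_\delta(C)$ denotes $\P(C,\Delta)$ with $\delta=1/\|\Delta\|$. The circuit $\Fix_b(C)$ is $C$ with its last input replaced by the constant $b$. The theory $\APX(O)$ \cite{CLOW26,KLOR26} is $\PV(O,\P)$ with the following \emph{counting axioms}, for all $O$-circuits $C$ and all $\delta^{-1},\delta'^{-1},\beta^{-1}\in\Log$.
\begin{description}
\item[Basic.] $\P_\delta(C)$ is a rational in $[0,1]$.
\item[Boundary.] If $C$ reads none of its inputs, then $\P_\delta(C)$ is its output.
\item[Precision Consistency.] $|\P_\delta(C)-\P_{\delta'}(C)|\le\delta+\delta'+\beta$.
\item[Local Consistency.] $\bigl|\P_\delta(C)-\frac12\P_\delta(\Fix_0(C))-\frac12\P_\delta(\Fix_1(C))\bigr|\le2\delta+\beta$.
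\end{description}
The symbols of $\hL$ obey the length bounds $\|\widehat f(s,\bar x)\|\le\|s\|$.

Let $\W$ be a new symbol with $\|\W(C)\|\le\|C\|$. Its \emph{witness axiom} for $O$-circuits says that if an $O$-circuit $C$ accepts an input $y$, then $\W(C)$ is an input that $C$ accepts. This is a universal sentence.

\begin{definition}
Let $K=O\cup\{\P,\W\}$. The theory $\APX^\ell(O)$ consists of $\PV(K)$, the counting and witness axioms for $O$-circuits, $\Sigma^b_1(K)\LIND$, and $\Sigma^b_2(K)\IND^\ell$.
\end{definition}

Using $\W$, every $\Sigma^b_1(O)$ formula is equivalent to a quantifier-free one. Hence every $\Sigma^b_2(O)$ formula is equivalent to a $\Sigma^b_1(K)$ formula, and $\APX^\ell(O)$ contains $\sS^2_2(O)$.

\section{Induction and the Dual Weak Pigeonhole Principle}

\subsection{Basic Counting Functionalities}

Fix $\delta^{-1}\in\Log$, and put $p(C)=\P_\delta(C)$ and $\eta=3\delta$. Local consistency then holds with error $\eta$. For a string $a$, let $C|a$ be the result of fixing the last $\|a\|$ inputs of $C$ to $a$, from right to left. The next lemma uses the bit-fixing method of \cite{CLOW26}, where closely related facts appear. We give the proof because we need errors that do not depend on circuit size.

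\begin{lemma}\label{lem:tools}
$\APX(O)$ proves the following, for $q\in\Log$ and rationals $\lambda_1,\dots,\lambda_q\in[-1,1]$.
\begin{enumerate}
\item[(a)] If $C_1,\dots,C_q$ have at least $j$ inputs each and $s_1,\dots,s_q\in\zo^j$, then some $a\in\zo^j$ satisfies
\[\textstyle\sum_i\lambda_i\,p(C_i|(a\oplus s_i))\ge\sum_i\lambda_i\,p(C_i)-qj\eta.\]
\item[(b)] If the $C_i$ have exactly $k$ inputs and $\sum_i\lambda_iC_i(z\oplus s_i)\le c$ for all $z$, then $\sum_i\lambda_i\,p(C_i)\le c+qk\eta$.
\item[(c)] If $C$ and $C'$ have $k\ge1$ inputs and compute the same function up to a given permutation of the inputs, then $|p(C)-p(C')|\le2k^3\eta$.
\item[(d)] If $B_0,B_1$ have $k\ge1$ inputs, then there are $a\in\zo^k$ and a circuit $B'$ computing $B_0(z)\land B_1(z\oplus a)$ such that $p(B')\le p(B_0)\,p(B_1)+21k^3\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose the bits of $a$ from right to left, each time taking the bit that gives the larger sum. By local consistency, the two candidate sums average to at least the current sum minus $q\eta$. The procedure is a $\PV(O,\P)$ function, so quantifier-free induction applies.

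(b) Apply (a) with $j=k$ and use the boundary axiom.

(c) First suppose that $C'(ubb'v)=C(ub'bv)$ for two fixed adjacent positions. By (a), some $v$ satisfies $p(C|v)-p(C'|v)\ge p(C)-p(C')-2\|v\|\eta$. Apply local consistency twice to each circuit and average over $b,b'$. This gives bits $b,b'$ with
\[
p(C|b'bv)-p(C'|bb'v)\ge p(C|v)-p(C'|v)-4\eta.
\]
The two circuits on the left compute the same function, so by (b) the left side is at most $2(k-2-\|v\|)\eta$. Thus $p(C)-p(C')\le2k\eta$, and the reverse bound is symmetric. A general permutation takes at most $\binom k2$ such steps, followed by one application of (b).

(d) Let $J(z,a)$ and $J'(a,z)$ both compute $B_0(z)\land B_1(z\oplus a)$. By (a) and the boundary axiom, some $z$ satisfies
\[
p(J'|z)-p(B_1)\,B_0(z)\ \ge\ p(J')-p(B_1)\,p(B_0)-2k\eta.
\]
The left side is at most $2k\eta$ by (b). Indeed, if $B_0(z)=0$ then $J'|z$ is identically zero, and if $B_0(z)=1$ then $J'|z$ computes $a\mapsto B_1(a\oplus z)$. Hence $p(J')\le p(B_0)p(B_1)+4k\eta$. By (c), $p(J)\le p(J')+16k^3\eta$. By (a), some $a$ has $p(J|a)\le p(J)+k\eta$. Take $B'=J|a$.
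\end{proof}

\subsection{An Upper Bound for dwPHP}

We work in $\APX(O)+\sS^2_2(O,\P)$ and suppose that an $O$-circuit $g$ maps $\zo^n$ onto $\zo^{n+1}$, where $n\ge1$. Replacing the first $n$ bits of a string by their image under $g$ makes the string one bit longer. By $\Sigma^b_1\LIND$, iterating this operation gives surjections
\[
G=(G_0,G_1)\colon\zo^n\to\zo^n\times\zo^n\qquad\text{and}\qquad D\colon\zo^n\to\zo^m,\quad m=2n+2.
\]

Put $\gamma=21m^3\eta$, and choose $\delta$ so that $\gamma\le1/(100m)$. For circuits with at most $m$ inputs, the errors in Lemma~\ref{lem:tools}(b) with $q\le4$ and in Lemma~\ref{lem:tools}(d) are at most $\gamma$. Local consistency also holds with error $\gamma$ when the two restrictions are replaced by any circuits computing the same functions.

For $r\in\zo^n$, define $\Gamma_r$ on strings by $\Gamma_r(\text{empty string})=r$ and $\Gamma_r(zb)=\Gamma_{G_b(r)}(z)$. On inputs of length $k$, it is computed by an $O$-circuit built from $k$ copies of $G$.

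\begin{lemma}[Approximate choice]\label{lem:choice}
Let $k\le m$. Let $R(x,z)$ and $B(z)$ be $O$-circuits, with $x\in\zo^n$ and $z\in\zo^k$, such that $B(z)=0$ implies $\exists x\,R(x,z)$. Then there is $r\in\zo^n$ such that every circuit $F$ computing $\neg R(\Gamma_r(z),z)$ has $p(F)\le p(B)+3m\gamma$.
\end{lemma}

\begin{proof}
For $v\in\zo^i$, let $e(r,v)$ be the value of $p$ on the natural circuit for $z\mapsto\neg R(\Gamma_r(z),zv)$, where $z\in\zo^{k-i}$. Consider the $\Sigma^b_2(O,\P)$ formula
\[
\psi(i):\qquad\exists v\in\zo^i\;\forall r\in\zo^n\;\;e(r,v)>p(B|v)+2(k-i)\gamma.
\]
The formula $\psi(k)$ is false. For $v\in\zo^k$, the boundary axiom gives $p(B|v)=B(v)$ and $e(r,v)=1-R(r,v)$. If $B(v)=1$ then no $r$ has $e(r,v)>1$, and if $B(v)=0$ then some $r$ has $e(r,v)=0$.

Suppose that $i<k$ and $\psi(i+1)$ is false, and let $v\in\zo^i$. For each bit $b$, choose $r_b$ with $e(r_b,bv)\le p(B|bv)+2(k-i-1)\gamma$. Since $G$ is onto, some $r$ has $G(r)=(r_0,r_1)$, and then $\Gamma_r(zb)=\Gamma_{r_b}(z)$. Two applications of local consistency give
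\[
e(r,v)\le\tfrac12e(r_0,0v)+\tfrac12e(r_1,1v)+\gamma\le p(B|v)+2(k-i)\gamma.
\]
So $\psi(i)$ is false. By $\Sigma^b_2(O,\P)\LIND$, $\psi(0)$ is false. This gives the bound $p(B)+2k\gamma$ for the natural circuit, and passing to $F$ costs at most $\gamma$ more.
\end{proof}

Let $D'\colon\zo^n\to\zo^k$ be a circuit and let $\|y\|\le n$. A circuit $B$ on $k$ inputs \emph{covers} $(D',y)$ if every $z$ with $B(z)=0$ equals $D'(x)$ for some $x$ with prefix $y$. For $a\in\zo^{k-1}$, define the \emph{fold} $A_a\colon\zo^k\to\zo^{k-1}$ by $A_a(z0)=z$ and $A_a(z1)=z\oplus a$.

\begin{lemma}[Folding]\label{lem:fold}
If $2\le k\le m$ and $B$ covers $(D',y)$, then there are $a$ and $B'$ such that $B'$ covers $(A_a\circ D',y)$ and $p(B')\le p(B)^2+2\gamma$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:tools}(d) to $B|0$ and $B|1$. If $B'(z)=0$, then $B$ rejects $z0$ or $(z\oplus a)1$, and $A_a$ maps both of these strings to $z$. So $B'$ covers $(A_a\circ D',y)$. By the AM--GM inequality and local consistency, $p(B|0)\,p(B|1)\le p(B)^2+2\eta$, and $2\eta\le\gamma$.
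\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We first derive a contradiction under the assumptions above. For a sequence $\bar a$ of shifts of lengths $m-1,m-2,\dots$, let $D_{\bar a}$ be $D$ followed by the corresponding folds. For a circuit $E$, let $\Fail(\bar a,y,E)$ be the circuit that rejects $z$ exactly when $E(z)$ has prefix $y$ and $D_{\bar a}(E(z))=z$. This circuit covers $(D_{\bar a},y)$. Lemma~\ref{lem:choice} gives a converse:
\begin{equation}\label{eq:choice}
\text{if $B$ covers $(D_{\bar a},y)$, then }p(\Fail(\bar a,y,\Gamma_r))\le p(B)+3m\gamma\text{ for some }r.
\end{equation}
We prove the following $\Sigma^b_1(O,\P)$ statement by induction on $j\le n$:
\[
\Phi(j):\quad\text{there are $y\in\zo^j$, a sequence $\bar a$ of $2j$ shifts, and $r\in\zo^n$ with }p(\Fail(\bar a,y,\Gamma_r))\le\tfrac12.
\]
For $j=0$, the constant-zero circuit is a cover because $D$ is onto, and we apply \eqref{eq:choice}.

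Let $y,\bar a,r$ witness $\Phi(j)$ with $j<n$. Put $F=\Fail(\bar a,y,\Gamma_r)$ and $F_b=\Fail(\bar a,yb,\Gamma_r)$. Pointwise $F_0+F_1-F=1$, so by Lemma~\ref{lem:tools}(b) some $b$ has $p(F_b)\le\frac34+\gamma$. Apply Lemma~\ref{lem:fold} twice, starting from $F_b$. The first application gives a cover of value at most $\frac9{16}+4\gamma$. The second gives a cover of $(D_{\bar a'},yb)$ of value at most $\frac{81}{256}+10\gamma$, where $\bar a'$ extends $\bar a$ by two shifts. Since $\frac{81}{256}+(3m+10)\gamma\le\frac12$, statement \eqref{eq:choice} yields $\Phi(j+1)$.

Now consider witnesses for $\Phi(n)$. The circuit $\Fail(\bar a,y,\Gamma_r)$ has $m-2n=2$ inputs. As $\|y\|=n$, it can reject only $z=D_{\bar a}(y)$. By local consistency and the boundary axiom, its value is at least $\frac34-2\eta>\frac12$. This is a contradiction, so $\APX(O)+\sS^2_2(O,\P)\vdash\dwPHP(O)$.

\emph{Item 1.} For every $b$ there is $b'$ with $\|b'\|=\|b\|^k$, and then $\ell(b')=\|b\|$. So the theory contains $\sS^2_2(O,\P)$.

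\emph{Item 2.} The sentence $\dwPHP(O)$ is $\forall\Sigma^b_2$ and the counting axioms are universal, so Theorem~\ref{thm:buss} applies.

\emph{Item 3.} We used $\Sigma^b_2$-induction only to obtain \eqref{eq:choice}. Replace $\Gamma_r$ by the circuit $E$ that, on input $z$, applies $\W$ to the $O$-circuit ``$x$ has prefix $y$ and $D_{\bar a}(x)=z$''. If $B$ covers $(D_{\bar a},y)$, then $\Fail(\bar a,y,E)\le B$ pointwise, so \eqref{eq:choice} follows from Lemma~\ref{lem:tools}(b). The rest of the proof is unchanged.

Finally, suppose that $\Theta_{\phi_{\rm r}}$ fails at $N$. Send $u$ to $(h(u),0)$ if $f_0(h(u))=u$, and to $(h(u),1)$ otherwise. This maps $f_b(x)$ to $(x,b)$, so it maps $[N]$ onto $[N]\times\zo$. Applying it twice maps $[N]$ onto $[4N]$. For $n=\|N\|$ we have $N<2^n$ and $2^{n+1}\le4N$, so we obtain an $\hL$-circuit that violates $\dwPHP(\hL)$.
\end{proof}

\subsection{Range Avoidance with Merlin--Arthur Queries}

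\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
Stretch $g$ to $G\colon\zo^n\to\zo^{2n}$ as above. Given a non-output of $G$, undo the stretching one step at a time with $\NP$ queries. Some step fails and exhibits a non-output of $g$. So it suffices to find a non-output of $G$.

For $\|v\|\le2n$, define
\[
\val(r,v)=\Pr_{z\in\zo^{2n-\|v\|}}\bigl[G(\Gamma_r(z))=zv\bigr],\qquad\val(v)=\max_{r\in\zo^n}\val(r,v).
\]
The empty string has value at most $2^{-n}\le\frac12$, because $G$ has at most $2^n$ outputs. Every output of $G$ has value $1$. If $G(r)=(r_0,r_1)$ and $\|v\|<2n$, then $\val(r,v)=\frac12\val(r_0,0v)+\frac12\val(r_1,1v)$.

Let $\theta=1/(20n^2)$, and let $M$ be the maximum of $\val(r,v)$ over all $r$ with a given prefix. Distinguishing $M\ge t+\theta$ from $M\le t$ is in $\prMA$: Merlin sends $r$ and Arthur samples. Querying all multiples $t$ of $\theta$ in $[0,1]$ estimates $M$ within $\theta$, whatever the answers outside the promise are. By choosing bits greedily, we can therefore find $r$ with $\val(r,v)\ge\val(v)-2n\theta$.

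Start with $v$ empty. While $\|v\|<2n$, find such near-optimal strings $r_0$ for $0v$ and $r_1$ for $1v$. If $(r_0,r_1)$ is not an output of $G$, which is an $\NP$ query, return it. Otherwise,
\[
\tfrac12\val(0v)+\tfrac12\val(1v)\le\val(v)+2n\theta.
\]
Replace $v$ by whichever of $0v$ and $1v$ has the smaller estimated value. This raises $\val(v)$ by at most $(2n+2)\theta$. If we reach $\|v\|=2n$, then $\val(v)\le\frac12+8n^2\theta<1$. So $v$ is not an output of $G$, and we return it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:derand}]
If $\prMA$ is solvable in $\P^{\NP}$, then $\Avoid\in\mathsf{FP}^{\NP}$. Apply this algorithm to the map that sends circuits of size $c2^n/n$ to their truth tables, for a small constant $c>0$, as in \cite{Kor21}. This defines the required language.

The converse is standard. A hard truth table yields a pseudorandom generator with logarithmic seed length \cite{IW97}. The generator derandomizes Arthur, which leaves a single $\NP$ query.
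\end{proof}

\section{Infinite Models and the Limits of Counting with Induction}

We first construct an adversary for a game with both search and counting moves (Section~\ref{sec:game}). We then show that adversaries yield models of induction (Section~\ref{sec:models}). Theorems~\ref{thm:main} and~\ref{thm:orient} follow in Sections~\ref{sec:proof} and~\ref{sec:orient}.

\subsection{Winning Strategies from Infinite Models}\label{sec:game}

Fix a countably infinite $\cL$-structure $\cM$ whose universe $\cU$ is disjoint from $\mathbb N$. Treat constants as functions of arity $0$, and let $d$ be the maximum arity in $\cL$.

A \emph{point} is an element of $[N]\cup\cU$. A \emph{matching} $\pi$ is a set of disjoint pairs, each with one point in $[N]$ and one in $\cU$. We write $\pi(\xi)$ for the mate of $\xi$. The matching \emph{determines} the table entry $f(\bar x)$ to be $y\in[N]$ if the points $\bar x$ and $y$ are matched and $f^{\cM}(\pi(\bar x))=\pi(y)$.

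A \emph{tree} is a decision tree that queries table entries, branches over $[N]$, and has leaves labelled $0$ or $1$. A matching \emph{decides} a tree if it determines the entries along a whole branch. It \emph{accepts} the tree if that branch ends in the label $1$.

\begin{definition}[Game $\mathcal G(N,Q)$]
The game has $Q$ rounds, and all trees have height at most $Q$. Let $\pi_0=\emptyset$. In round $i$ the inspector makes one of the following moves, and the adversary replies with a matching $\pi_i\supseteq\pi_{i-1}$.
\begin{itemize}
\item \emph{Search.} The inspector names a finite family of trees. If some matching extending $\pi_{i-1}$ accepts a member of the family, then $\pi_i$ must accept a member.
\item \emph{Counting.} The inspector names a finitely supported distribution $\cT_i$ on trees. The adversary also names a number $p_i\in[0,1]$.
\end{itemize}
The adversary wins if $|\pi_Q|\le N/2$ and the counting rounds satisfy two conditions.
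\begin{enumerate}
\item If $\cT_i$ is concentrated on one tree, then $\pi_i$ decides that tree and $p_i$ is the label reached.
\item If $\cT_i=\frac12\cT_j+\frac12\cT_k$, then $|p_i-\frac12p_j-\frac12p_k|\le1/Q$.
\end{enumerate}
\end{definition}

\begin{theorem}[Winning strategy]\label{thm:game}
If $Q$ is sufficiently large in terms of $d$ and $N\ge Q^{17}$, then the adversary has a deterministic winning strategy in $\mathcal G(N,Q)$.
\end{theorem}

We use the parameters
\[
H=Q^2\ge(d+1)Q,\qquad s=Q^5,\qquad w=2Q^8\ge(Qs+1)H,\qquad\tau=1/(16Q^4).
\]
Fix $S\subseteq\cU$ with $|S|=N$. Choose a random function $\omega$ on points, with independent values. The value $\omega(\xi)$ is uniform in $S$ if $\xi\in[N]$, and uniform in $[N]$ if $\xi\in\cU$.

The \emph{run} of a tree $T$ from a matching $\pi$ traverses $T$ using a private copy of $\pi$. To answer a query $f(\bar x)$, it looks up the mates of the points $\bar x$, applies $f^{\cM}$, and looks up the mate of the result. When it needs the mate of an unmatched point $\xi$, it \emph{reads} $\omega(\xi)$. If $\omega(\xi)$ is already matched in the private copy, the run \emph{aborts}. Otherwise it adds the pair $\{\xi,\omega(\xi)\}$. A run reads at most $H$ points. It accepts if it reaches a leaf labelled $1$, and it outputs its private matching.

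More generally, an \emph{extension procedure} from $\pi$ is a deterministic procedure that adaptively reads $\omega$ at points unmatched in $\pi$. It either aborts or outputs a matching that extends $\pi$ and contains $\{\xi,\omega(\xi)\}$ for every point $\xi$ that it read. Any other pair that it adds is called \emph{forced}. An aborting procedure is regarded as adding no pairs.

\begin{lemma}[Merging]\label{lem:merge}
Fix $\pi$. Let $A$ be the run of a tree from $\pi$. Let $B$ be an extension procedure from $\pi$ that reads at most $v$ points and adds at most $v$ pairs. With probability at least $1-2Hv/N$, the following holds: if neither procedure aborts and $A$ reads no point of a forced pair of $B$, then the union of their outputs is a matching.
\end{lemma}

\begin{proof}
Let $E_1$ be the event that $A$ reads a point $\xi$ that $B$ does not read, and $\omega(\xi)$ lies in a pair added by $B$. Condition on the computation of $B$. The values that $B$ did not read remain independent and uniform, and $A$ reads at most $H$ of them. Hence $\Pr[E_1]\le Hv/N$. Define $E_2$ by exchanging the roles of $A$ and $B$. In the same way, $\Pr[E_2]\le vH/N$.

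Suppose that the hypotheses hold but the union is not a matching. Then there are distinct intersecting pairs $e$ and $e'$ in the outputs of $A$ and $B$, respectively. Neither pair belongs to the other output, so neither belongs to $\pi$. Write $e=\{\xi,\omega(\xi)\}$, where $A$ reads $\xi$. Then $B$ does not read $\xi$.

If $\omega(\xi)\in e'$, then $E_1$ occurs. Otherwise $\xi\in e'$, so $e'$ is not forced. Thus $e'=\{\zeta,\omega(\zeta)\}$, where $B$ reads $\zeta$ and $A$ does not. It follows that $\zeta\ne\xi$, so $\omega(\zeta)=\xi$ and $E_2$ occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
The game has finite length and perfect information, so it is determined. It therefore suffices to give a randomized strategy that wins with positive probability against each deterministic inspector. Fix such an inspector.

\paragraph{The strategy.} In a search round, if an accepting extension exists, take the first inclusion-minimal one in a fixed enumeration. This adds at most $H$ pairs and does not read $\omega$. If there is no accepting extension, leave the matching unchanged.

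In a counting round, draw $s$ independent trees from $\cT_i$, using coins that are independent of $\omega$. Run each of them separately from $\pi_{i-1}$. Let $\pi_i$ be the union of the outputs, and let $p_i$ be the fraction of runs that accept. If a run aborts or the union is not a matching, give up.

All matchings that occur have size at most $w\le N/2$. Condition 1 holds unless the adversary gives up, because all runs of a single tree from $\pi_{i-1}$ coincide.

Every point read before round $i$ is matched in $\pi_{i-1}$. Hence, conditioned on the history before round $i$, the values of $\omega$ at the unmatched points are independent and uniform. All probability estimates below for round $i$ are made under this conditioning, which fixes $\pi_{i-1}$ and $\cT_i$.

\paragraph{Giving up.} A run aborts with probability at most $Hw/N$. By Lemma~\ref{lem:merge}, two runs fail to merge with probability at most $2H^2/N$. So the adversary gives up at some time with probability at most $Q(sHw+s^2H^2)/N\le2w^2/N$.

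\paragraph{Three exceptional events.} Fix a counting round $i$, and define
\[
\mu_i=\Pr_{T\sim\cT_i}[\text{the run of $T$ from $\pi_{i-1}$ accepts}].
\]
This quantity depends on $\omega$. Call a point \emph{heavy} if the run of $T\sim\cT_i$ from $\pi_{i-1}$ reads it with probability at least $\tau$. There are at most $H/\tau$ heavy points. For fixed $\omega$, the $s$ sampled runs are independent and identically distributed. This gives the first two bounds.
\begin{enumerate}
\item[(i)] By Hoeffding's inequality, $|p_i-\mu_i|>1/(4Q)$ with probability at most $2e^{-s/(8Q^2)}$.
\item[(ii)] With probability at most $(H/\tau)e^{-\tau s}$, some heavy point is read by none of the sampled runs.
\end{enumerate}
Next, fix all sampling coins. The play from round $i$ to the end is then an extension procedure $B$ from $\pi_{i-1}$, with $v=w$ and output $\pi_Q$. It aborts if the adversary gives up. Call a tree \emph{bad} if its run from $\pi_{i-1}$ aborts, or if the conclusion of Lemma~\ref{lem:merge} fails for this run and $B$. Each fixed tree is bad with probability at most $3Hw/N$. Markov's inequality gives the third bound.
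\begin{enumerate}
\item[(iii)] With probability at most $24QHw/N$, the bad trees have $\cT_i$-measure more than $1/(8Q)$.
\end{enumerate}
The probability that the adversary gives up, or that one of (i)--(iii) occurs in some round, is at most
\[
8Q^{16}/N+2Qe^{-Q^3/8}+16Q^7e^{-Q/16}+48Q^{12}/N<1.
\]
Fix an outcome in which none of these events occurs.

\paragraph{Condition 2.} Define
\[
p_i^*=\Pr_{T\sim\cT_i}[\text{the run of $T$ from $\pi_Q$ accepts}].
\]
This is a linear function of $\cT_i$, and it is the same function for every round. So condition 2 follows once we show that $|p_i-p_i^*|\le1/(2Q)$. By (i), it suffices to show that $|\mu_i-p_i^*|\le1/(4Q)$.

The forced pairs of $B$ come from search rounds after round $i$. They contain at most $2QH$ points, all unmatched in $\pi_i$. By (ii), every heavy point is matched in $\pi_i$, so none of these points is heavy. Hence the trees whose run from $\pi_{i-1}$ reads one of them have measure at most $2QH\tau=1/(8Q)$. By (iii), for all $T$ outside a set of measure $1/(4Q)$, the run of $T$ from $\pi_{i-1}$ has an output $\sigma$ such that $\sigma\cup\pi_Q$ is a matching.

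For such a tree $T$, we claim that the run from $\pi_Q$ follows the same branch and does not abort. We show by induction on the lookups that the private matching of this second run contains that of the first run and is contained in $\sigma\cup\pi_Q$. Suppose both runs look up $\xi$. If $\xi$ is matched in the second run, its mate is $\sigma(\xi)$, because $\sigma\cup\pi_Q$ is a matching. Otherwise $\xi$ is unmatched in both runs, and both read $\omega(\xi)$. Then $\{\xi,\omega(\xi)\}\in\sigma$, so $\omega(\xi)$ is unmatched in the second run, which adds the same pair. This proves the claim, and hence $|\mu_i-p_i^*|\le1/(4Q)$.
\end{proof}

\subsection{From Adversaries to Models of Induction}\label{sec:models}

Let $K$ be a finite set of oracle symbols. Let $\Ax$ be a finite set of universal sentences in the language of $\PV(K)$ with a new constant $\nu$. A \emph{call} is a symbol of $K$ together with a tuple of arguments.

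\begin{definition}
An \emph{$(N,Q)$-responder} for $\Ax$ is a deterministic online rule for answering any sequence of at most $Q$ calls, each of length at most $Q$. Its answers obey the length bounds and agree on repeated calls. Moreover, take any instance of an axiom of $\Ax$, with $\nu=N$. If every call made in evaluating the instance occurs in the transcript, then the instance must evaluate to true.
\end{definition}

\begin{lemma}\label{lem:model}
Suppose that, for some $c>0$ and all large $n$, there is a $(2^n,\lfloor2^{cn}\rfloor)$-responder for $\Ax$. Then, for every short $\ell$, the following theory is consistent:
\[
\PV(K)+\Ax+\Sigma^b_1(K)\LIND+\Sigma^b_2(K)\IND^\ell.
\]
\end{lemma}

\begin{proof}
\emph{Step I: A universal theory.} Add an oracle symbol $\V$ with $\|\V(C)\|\le\|C\|$. Call a polynomial-time machine with oracles $K\cup\{\V\}$ \emph{frugal} if it makes $n^{o(1)}$ calls to $\V$ on inputs of length at most $n$, uniformly over all oracles that obey the length bounds. Frugal machines are closed under composition.

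Extend the language of $\PV(K)$ by a symbol for each frugal machine. Let $U_0$ be the set of universal sentences of this language that hold in all standard structures. It includes the axioms of $\PV(K)$. Let $U$ consist of $U_0$, $\Ax$, and the witness axiom for $\V$ on $K$-circuits.

\medskip\noindent\emph{Step II: $U$ is consistent.} Otherwise, by Herbrand's theorem, $U_0$ is inconsistent with finitely many closed instances of the other axioms. A single frugal machine evaluates all of these instances from the value of $\nu$. For $\nu=2^n$, it makes at most $t=n^{O(1)}$ calls, each of length at most $t$. At most $r=n^{o(1)}$ of these are calls to $\V$. Choose $n$ so large that $2^rt\le Q=\lfloor2^{cn}\rfloor$.

Run this machine, passing its $K$-calls to the responder. Answer repeated calls to $\V$ consistently, and handle the $j$-th new call $\V(C)$ as follows. Put $b_j=2^{r-j}t$. Ask whether there is a sequence of at most $b_j$ further calls, each of length at most $Q$, after which the responder's transcript contains an accepting computation of $C$ on some input $y$. If there is, make these calls and answer $y$. If there is not, answer with the empty string.

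The responder receives at most $t+\sum_jb_j=2^rt\le Q$ calls in total, so all instances of $\Ax$ evaluate to true. After the $j$-th new call to $\V$ has been answered, it receives at most
\[
t+\sum_{j'>j}b_{j'}=b_j
\]
further calls. So if the search for that call failed, the final transcript contains no accepting computation of $C$. If the search succeeded, the transcript shows that $C$ accepts $\V(C)$. In both cases, every evaluated instance of the witness axiom for this call is true.

Extend the answers to total oracles that obey the length bounds. The resulting standard structure satisfies $U_0$ and all the chosen instances, which is a contradiction.

\medskip\noindent\emph{Step III: Induction.} Let $\cH\models U$ be given by Theorem~\ref{thm:avigad}. In $U$, every $\Sigma^b_1(K)$ formula is equivalent to a quantifier-free one: build the $K$-circuit that checks a witness, apply $\V$, and check the result.

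Suppose that $\psi\in\Sigma^b_1(K)$ and that $\psi(0)\land\neg\psi(\|b\|)$ holds in $\cH$. Binary search on the quantifier-free version of $\psi$ finds $i<\|b\|$ with $\psi(i)\land\neg\psi(i+1)$. This procedure makes $O(\log\|b\|)$ calls to $\V$, so it is frugal. Its correctness is a sentence of $U_0$. Hence $\cH\models\Sigma^b_1(K)\LIND$.

Now let $\psi\in\Sigma^b_2(K)$. Write $\psi(i)$ as $\exists y\,\chi(i,y)$, where $\chi$ is quantifier-free and includes the bound on $y$. Suppose that $\chi(0,y_0)$ holds in $\cH$, and that $\psi(i)\to\psi(i+1)$ for all $i<\ell(b)$. By Theorem~\ref{thm:avigad}, there are finitely many terms $t_j$, with parameters, such that
\[
\cH\models\forall i\,\forall y\;\Bigl(i<\ell(b)\land\chi(i,y)\to\bigvee_j\chi(i+1,t_j(i,y))\Bigr).
\]
Consider the machine that takes $b$, $y_0$, and all parameters as input and starts at $(0,y_0)$. While $i<\ell(b)$, it moves from $(i,y)$ to the first pair $(i+1,t_j(i,y))$ that satisfies $\chi$. It halts if there is no such pair.

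The bound in $\chi$ keeps all values polynomially long. Since $\ell$ is short, the machine is frugal. A sentence of $U_0$ says that if $\chi(0,y_0)$ holds, then the final pair $(i,y)$ satisfies $\chi$, and either $i=\ell(b)$, or $i<\ell(b)$ and no $t_j$ succeeds. The second alternative is excluded in $\cH$. Therefore $\cH\models\psi(\ell(b))$.
\end{proof}

\subsection{Unprovability in \texorpdfstring{$\APX^\ell(\hL)$}{the Extended Theory}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As in \cite{KLOR26}, we may assume that $\phi$ is quantifier-free. Indeed, adding Skolem functions gives a universal sentence $\forall\bar y\,\neg\phi'$ in a larger finite language that has an infinite model and implies $\forall\bar x\,\neg\phi$. In any model where $\Theta_{\phi'}$ fails at $\nu$, the elements below $\nu$ form a structure satisfying this sentence. So $\Theta_\phi$ fails there as well.

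Let $\cM$ be a countably infinite model of $\forall\bar x\,\neg\phi$, and let $K=\hL\cup\{\P,\W\}$. Let $\Ax$ consist of the counting and witness axioms for $\hL$-circuits, together with
\[
\nu\ge1,\qquad\operatorname{Closed}(\nu),\qquad\forall\bar x<\nu\;\neg\phi^{[\nu]}(\bar x).
\]
By Lemma~\ref{lem:model}, it suffices to construct an $(N,Q)$-responder for $\Ax$ when $Q=\lfloor N^{1/17}\rfloor$ is large.

\paragraph{The responder.} We interpret $\widehat f(s,\bar u)$ as the table entry $f(\bar u)$ if $s=N$ and $\bar u$ is a tuple from $[N]$, and as $0$ otherwise. Evaluating an $\hL$-circuit $C$ on an input $z$, gate by gate, then defines a tree $T_{C,z}$ of height at most $\|C\|$. Let $\cT_C$ be the distribution of $T_{C,z}$ for uniform $z$. Note that $\cT_C=\frac12\cT_{\Fix_0(C)}+\frac12\cT_{\Fix_1(C)}$.

The responder plays the inspector against the winning strategy of Theorem~\ref{thm:game}. It remembers its answers, and it answers malformed calls with $0$.
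\begin{itemize}
\item For a table entry, it makes a search move with a single tree, which queries that entry and has all leaves labelled $1$. An accepting extension exists, because $\cU$ is infinite and at least $N/2$ points of $[N]$ are unmatched. So the new matching determines the entry, and the responder returns its value.
\item For $\W(C)$, it makes a search move with the family of all trees $T_{C,y}$. It returns an input $y$ whose tree is accepted by the new matching, or the empty string if there is none.
\item For $\P(C,\Delta)$, it makes the counting move $\cT_C$, unless it has already done so for $C$, and obtains a number $p_C$. It returns $p_C$ rounded to the nearest multiple of $2^{-\lceil\log\|\Delta\|\rceil}$. The rounding error is at most $\delta/2$, where $\delta=1/\|\Delta\|$.
\end{itemize}
Each call uses at most one round. Complete the play arbitrarily, and let $\pi$ be the final matching. All answers to table entries agree with $\pi$.

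\paragraph{The axioms.} The sentences $\nu\ge1$ and $\operatorname{Closed}(\nu)$ hold by construction.

Suppose that $\phi^{[N]}(\bar x)$ is evaluated for some $\bar x<N$. Extend $\pi$ to an injection of all of $[N]$ into $\cU$. This injection sends the value of each term of $\phi$ to the value of the same term in $\cM$ at the image of $\bar x$. Since $\cM\models\forall\bar x\,\neg\phi$, the formula evaluates to false, as required.

Suppose that the transcript contains the call $\W(C)$ and an accepting computation of $C$ on $y$. Then $\pi$ accepts $T_{C,y}$, so an accepting extension existed at the time of the call. Hence $\W(C)$ is an input whose tree $\pi$ accepts, and the witness axiom holds.

The basic axiom is immediate. Precision consistency holds because both answers are roundings of $p_C$. The boundary axiom follows from condition 1 of the game. By condition 2, the error in local consistency is at most $1/Q+\delta$. This is at most $2\delta$, since $\|\Delta\|\le Q$.
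\end{proof}

\subsection{A Principle that Separates \texorpdfstring{$\APX$ from $\sS^2_2$}{APX1 from S22}}\label{sec:orient}

Let $\alpha$ be an oracle with $\|\alpha(x)\|\le\|x\|$. Say that a vertex $x$ of the hypercube $\zo^n$ \emph{claims} the edge to $x\oplus e_i$ if the $i$-th bit of $\alpha(x)$ is $1$. Let $\mathsf{Orient}$ be the following $\forall\Sigma^b_1(\alpha)$ sentence: for every $n\in\Log$ with $n\ge1$, either some vertex claims at most $2n/3$ edges, or some edge is claimed by both of its ends.

\begin{proof}[Proof of Theorem~\ref{thm:orient}]
\emph{Provability.} Argue in $\APX(\alpha)$, and suppose that $\mathsf{Orient}$ fails at $n$. Let $C_i(x)$ be the $i$-th bit of $\alpha(x)$. For all $x$, we have $C_i(x)+C_i(x\oplus e_i)\le1$ and $\sum_iC_i(x)\ge2n/3$. Lemma~\ref{lem:tools}(b) gives $p(C_i)\le\frac12+n\eta$ and $\sum_ip(C_i)\ge2n/3-n^2\eta$. These bounds are contradictory when $\eta<1/(12n)$.

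\medskip\noindent\emph{Unprovability.} We use the closure method familiar from proof complexity lower bounds on expanders. Let $n$ be large. Call $Y\subseteq\zo^n$ \emph{closed} if every vertex outside $Y$ has fewer than $n/6$ neighbours in $Y$. Intersections of closed sets are closed, so every set $X$ has a least closed superset $\cl(X)$. It is obtained by adding offending vertices one at a time.

By the edge-isoperimetric inequality \cite{Har64}, any $u$ vertices span at most $\frac u2\log_2u$ edges. It follows that $|\cl(X)|\le2|X|$ whenever $|X|\le2^{n/7}$. Otherwise, after $|X|$ additions we would have $2|X|$ vertices spanning at least $|X|n/6>|X|\log_2(2|X|)$ edges.

A \emph{state} assigns values of $\alpha$ on a closed set $Y$ so that every vertex of $Y$ claims more than $2n/3$ edges and no edge inside $Y$ is claimed twice. A state on $Y$ extends to any closed $Y'\supseteq Y$ with $|Y'|\le2^{n/6}$. To see this, note that every subset of $Y'$ has average degree at most $n/6$. So we can order $Y'\setminus Y$ so that each vertex has at most $n/6$ earlier neighbours in $Y'\setminus Y$. Let each new vertex claim all its edges except those that lead to $Y$ or to earlier vertices. It gives up fewer than $n/3$ edges.

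Let $K=\{\alpha,\W\}$. Let $\Ax$ consist of the witness axiom for $\alpha$-circuits, $\nu\ge2$, and the failure of $\mathsf{Orient}$ in dimension $\|\nu\|-1$. We construct a $(2^n,Q)$-responder for $Q=\lfloor2^{n/14}\rfloor$. It interprets $\alpha$ as zero on strings of length other than $n$. It maintains a set $X$, initially empty, and a state on $\cl(X)$.
\begin{itemize}
\item On a call $\alpha(x)$ with $\|x\|=n$, it adds $x$ to $X$, extends the state, and answers accordingly.
\item On a new call $\W(C)$, it checks whether some state extending the current one determines an accepting computation of $C$ on some input $y$. If so, it adds the queried vertices to $X$, restricts that state to the new $\cl(X)$, and answers $y$. Otherwise it answers with the empty string.
\end{itemize}
Throughout, $|X|\le Q^2\le2^{n/7}$, so the required extensions exist. No state exhibits a solution to $\mathsf{Orient}$. The witness axiom holds because later states extend earlier ones.

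By Lemma~\ref{lem:model}, $\PV(K)+\Ax+\Sigma^b_1(K)\LIND$ is consistent. This theory contains $\sS^2_2(\alpha)$ and refutes $\mathsf{Orient}$.
\end{proof}

\end{document}
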